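\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\dd{\mathrm{d}}
\def\LL{\mathcal{L}}
\def\TT{\mathcal{T}}
\def\EE{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\let\e\varepsilon

\begin{document}
\title[Sharp Range of Optimality of the Triangular Lattice]{The Sharp Range of Optimality of the Triangular Lattice for Particle Systems with Wasserstein Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an energy on atomic measures in the plane, in which the quadratic transport cost to the Lebesgue measure competes with an entropy of order $\alpha$ of the weights. Bourne, Peletier and Theil proved that the triangular lattice is optimal for $\alpha=1/2$, and Bourne and Cristoferi extended this to $\alpha\le0.583$. We prove that it is optimal if and only if $\alpha\le 12/7$. Below this threshold we also prove a quadratic stability estimate.

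The result includes the Shannon entropy, and it proves the planar quadratic case of a conjecture of Bouchitt\'e, Jimenez and Mahadevan. For the transport cost $|x-y|^p$ we show that their conjecture is true in the plane for $1\le p\le6$ and false for $p\ge52$.

The proof of the main theorem bounds the volume under a family of paraboloids. Low paraboloids are removed before Euler's formula is applied, and their contribution is estimated by the coarea formula. No lower bound on the weights is needed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The setting}
Among all ways of dividing a large planar region into a given number of cells, the honeycomb asymptotically has the least total moment of inertia. This is a theorem of L.~Fejes T\'oth~\cite{FT}. In models of block copolymers, in optimal location and in variable-rate quantization, one pays for each cell according to its size, and small cells are cheap. It is then not clear that the cells should be of equal size at all. In this paper we determine, for a standard family of such models, exactly when the honeycomb remains optimal.

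Let $\Omega\subset\R^2$ be bounded. A \emph{configuration} is a measure
\[
\mu=\sum_{z\in Z}v_z\delta_z,\qquad Z\subset\Omega\text{ finite},\quad v_z>0,\quad \sum_{z\in Z}v_z=|\Omega|.
\]
Its transport cost with exponent $p\ge1$ is
\begin{equation}\label{def:W}
W_p(\LL_\Omega,\mu)=\inf\Big\{\sum_{z\in Z}\int_{A_z}|x-z|^p\,\dd x:\ (A_z)\text{ partitions }\Omega,\ |A_z|=v_z\Big\}.
\end{equation}
The infimum is attained, and the sets $A_z$ of an optimal partition are called \emph{cells}. Throughout the paper $\alpha\ge0$. The R\'enyi entropy of $\mu$ is
\[
H_\alpha(\mu)=\frac1{1-\alpha}\log\sum_z\Big(\frac{v_z}{|\Omega|}\Big)^\alpha,
\qquad
H_1(\mu)=-\sum_z\frac{v_z}{|\Omega|}\log\frac{v_z}{|\Omega|}.
\]

Bourne, Peletier and Theil~\cite{BPT} proved crystallization for the energy $W_2+\lambda\sum_z v_z^{\alpha}$ with $\alpha=1/2$. Bouchitt\'e, Jimenez and Mahadevan~\cite[Section~3.6]{BJM} had conjectured that the optimal asymptotic constant in the corresponding constrained problem does not depend on $\alpha<1$. The best previous result that we know of is due to Bourne and Cristoferi~\cite{BC}, who proved this in the plane for $p=2$ and $\alpha\le0.583$.

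\subsection{Setting up the results: Normalized energy}
Let $\TT$ be the triangular lattice of density one. Let $\gamma_p$ be the integral of $|x|^p$ over a regular hexagon of unit area centred at the origin, and write $c_6=\gamma_2=5\sqrt3/54$. Define
\[
E_\alpha(\mu)=W_2(\LL_\Omega,\mu)+c_6\sum_{z\in Z}f_\alpha(v_z),
\qquad
f_\alpha(v)=-v\int_1^v t^{\alpha-2}\,\dd t.
\]
Thus $f_\alpha(v)=(v^\alpha-v)/(1-\alpha)$ for $\alpha\ne1$, and $f_1(v)=-v\log v$. The lattice $\TT$ with unit weights has energy $c_6$ per unit area. Any other positive coefficient in front of the sum reduces to this one by dilating $\Omega$, up to a constant factor and an additive constant. The rescaled energy of~\cite{BPT} is $E_{1/2}+2c_6|\Omega|$. Note that $f_\alpha(v)$, and hence $E_\alpha(\mu)$, is non-increasing in $\alpha$.

For the constrained problem we take the unit square $Q$ and set
\[
C_p(\alpha)=\inf_\mu\, e^{pH_\alpha(\mu)/2}\,W_p(\LL_Q,\mu).
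\]
Replacing $\mu$ by $k^2$ scaled copies multiplies $e^{H_\alpha}$ by $k^2$ and does not increase this product. So for $\alpha<1$,
\[
C_p(\alpha)=\lim_{L\to\infty}L^{\frac p{2(1-\alpha)}}\inf\Big\{W_p(\LL_Q,\mu):\sum_zv_z^\alpha\le L\Big\},
\]
which is the constant of~\cite{BJM}. Fejes T\'oth's theorem gives $C_p(0)=\gamma_p$. In the plane, the conjecture therefore says that $C_p(\alpha)=\gamma_p$ for all $\alpha<1$.

\subsection{Results}

\begin{theorem}\label{th:lower}
Let $\Omega$ be a convex polygon with at most six sides, and let $\alpha\le12/7$. Then every configuration satisfies
\begin{equation}\label{eq:lower}
E_\alpha(\mu)\ge c_6|\Omega|.
\end{equation}
\end{theorem}

For $\alpha=1/2$ this is~\cite[Theorem~1]{BPT}. Both the constant and the range of $\alpha$ are sharp:

\begin{theorem}\label{th:limit}
Let $\Omega$ be non-empty, bounded and open, with $|\partial\Omega|=0$. Let $e_\alpha(R)$ be the infimum of $E_\alpha/|R\Omega|$ over configurations on $R\Omega$. Then
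\[
\lim_{R\to\infty}e_\alpha(R)=c_6\quad\text{if }\alpha\le\tfrac{12}7,
\qquad
\limsup_{R\to\infty}e_\alpha(R)<c_6\quad\text{if }\alpha>\tfrac{12}7 .
\]
\end{theorem}

The next theorem treats equality and near equality. It applies to all configurations, whether or not they are minimizers.

\begin{theorem}\label{th:stab}
Let $\Omega$ be as in Theorem~\ref{th:lower}, and set $D=E_\alpha(\mu)-c_6|\Omega|$.
\begin{itemize}
\item[(a)] If $\alpha\le12/7$ and $D=0$, then $v_z=1$ for all $z$, and $Z$ lies in a congruent copy of $\TT$.
\item[(b)] If $\alpha<12/7$, then there are a set $Z'\subset Z$ and regular hexagons $X_z$ of unit area centred at the points $z\in Z'$, such that
\[
\sum_{z\in Z\setminus Z'}v_z+\sum_{z\in Z'}|A_z\triangle X_z|^2\le C D.
\]
The constant $C$ depends only on $\alpha$.
\end{itemize}
\end{theorem}

Equality with many particles occurs under periodic boundary conditions.

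\begin{theorem}\label{th:per}
Theorems~\ref{th:lower} and~\ref{th:stab}(a) also hold when $\Omega$ is a flat torus and $|x-z|$ is the geodesic distance.
\end{theorem}

The last theorem concerns the conjecture of~\cite{BJM}.

\begin{theorem}\label{th:p}
\begin{itemize}
\item[(a)] $C_2(\alpha)=c_6$ if and only if $\alpha\le12/7$.
\item[(b)] If $1\le p\le6$, then $C_p(\alpha)=\gamma_p$ for all $\alpha\le1$.
\item[(c)] If $p\ge52$ and $m=p/2-1$, then $C_p(\alpha)<\gamma_p$ for all
\[
\alpha>\alpha_p:=\tfrac13(m+2)^2\sqrt m\,(3/4)^m .
\]
Here $\alpha_p<0.92$, and $\alpha_p\to0$ as $p\to\infty$.
\end{itemize}
\end{theorem}

\subsection{Discussion}

\emph{Small cells.}
The proofs in~\cite{BPT,BC} follow Gruber's proof~\cite{Gruber} of Fejes T\'oth's theorem. The energy of a cell is bounded from below by an affine function of its area and its number of sides, and these bounds are summed using Euler's formula. We use this scheme too. The affine bound fails for very small cells with fewer than six sides. Both papers exclude such cells by a lower bound on the weights of a minimizer, and~\cite{BC} treats the remaining $\alpha<1$ only under an unproved assumption on minimizers. Here the small cells are left out of Euler's formula and estimated separately, in Lemma~\ref{lem:small}.

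\emph{The number $12/7$.}
Let $\alpha>1$, and move a small mass $\e$ to new particles at the vertices of the honeycomb. To first order this saves $\frac{12}5c_6\e$ in transport and costs $\frac\alpha{\alpha-1}c_6\e$ in entropy. The two balance at $\alpha=12/7$. Theorem~\ref{th:lower} says that no other competitor wins earlier.

\emph{Variable-rate quantization.}
The number $C_2(1)/2$ is the planar constant in Zador's theorem on entropy-constrained quantization~\cite{GLL}. Gersho's conjecture~\cite{Gersho,GN} predicts that it equals the fixed-rate constant $5/(36\sqrt3)$. Theorem~\ref{th:p}(a) confirms this.

\emph{Other transport costs.}
For $p\ne2$ the cells are in general not polygons. We avoid this difficulty by slicing the dual potential into unions of discs and using a different power diagram for each slice. Applying power diagrams and Euler's formula to unequal discs is a classical idea in packing and covering; see~\cite{FT,Blind}. We do not decide the conjecture for $6<p<52$, and we do not find the exact threshold in $\alpha$ for any $p\neq2$.

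\emph{Duality.}
The link between semi-discrete transport and power diagrams can be found in~\cite{AHA}. Duality and Euler's formula are also combined in the computer-assisted proof of Coulomb crystallization announced by Muratov and Simon~\cite{MS}. The proofs below need only a few evaluations of elementary functions.

\section{Preliminaries}

In the proofs it is convenient to use the regular hexagon of circumradius one. We denote its area by $a$ and its second moment by $\beta$:
\[
a=\frac{3\sqrt3}2,\qquad \beta=a^2c_6=\frac{5a}{12}=1.08253\ldots
\]
We write $B_r$ for the open disc of radius $r$ centred at the origin.

\subsection{Paraboloids and a dual formulation}\label{sec:dual}
Take a configuration with weights $v_i$, and let $D_*=E_{12/7}(\mu)-c_6\sum_iv_i$. Dilate the domain, the points and the cells by $\sqrt a$, and call the results $\Omega$, $z_i$ and $A_i$, so that $|A_i|=av_i$. Set
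\[
w_i=v_i^{5/7},\qquad u_i(x)=w_i-|x-z_i|^2,\qquad u=\max_iu_i .
\]
Then
\[
a^2D_*=\sum_i\int_{A_i}|x-z_i|^2\,\dd x+\frac{|\Omega|}6-\frac7{12}\sum_i|A_i|w_i .
\]
Since $\beta w_i^{12/5}=\frac5{12}|A_i|w_i$, this can be written as
\begin{equation}\label{eq:dual}
a^2D_*=\sum_i\delta_i+\beta\sum_iw_i^{12/5}-\int_\Omega\big(u-\tfrac16\big),
\qquad \delta_i:=\int_{A_i}(u-u_i)\ge0 .
\end{equation}

\subsection{Power diagrams and their average number of sides}
Consider finitely many functions $w_i-|x-z_i|^2$ with distinct $z_i$ on a convex polygon $\Omega$. The \emph{power cell} $P_i$ is the subset of $\Omega$ on which the $i$th function is the largest. The differences of these functions are affine, so the power cells of positive area partition $\Omega$ into convex polygons. The following consequence of Euler's formula is standard~\cite{FT,BPT}.

\begin{lemma}[At most six sides on average]\label{lem:euler}
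If a convex polygon with at most six sides, or a flat torus, is partitioned into convex polygons with $n_i$ sides, then $\sum_i(n_i-6)\le0$.
\end{lemma}

\begin{proof}
Give a corner of angle $\theta$ the weight $2\pi/3-\theta$. The corners of a convex $n$-gon have total weight $(6-n)\pi/3$. At a point that is not a corner of the domain, the corners that meet have total angle $2\pi$ or $\pi$. There are then at least three or two of them, respectively, so their total weight is non-negative. At a corner of the domain the total weight is at least the weight of that corner. The weights of the corners of the domain have a non-negative sum.
\end{proof}

\subsection{A truncated paraboloid over a polygon}
For $0\le\eta\le1/5$ define
\begin{gather*}
\theta(\eta)=\arctan\sqrt{\frac{3\eta}{2-\eta}},\qquad
j(\eta)=\frac{\sqrt{3\eta(2-\eta)}}4-\frac{1-\eta^2}2\,\theta(\eta),\\
K_n(\eta)=\frac\pi2(1-\eta^2)+nj(\eta).
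\end{gather*}
Then $j(0)=0$, $j'(\eta)=\eta\theta(\eta)$, $\theta(1/5)=\pi/6$ and $K_6(1/5)=\frac{36}{25}\beta$.

\begin{lemma}[Bound for polygons]\label{lem:poly}
Let $P$ be a convex $n$-gon, $b>0$, $0\le\eta\le1/5$ and $r^2\ge(1+\eta)b$. Then
\[
\int_{P\cap B_r}(b-|x|^2)\,\dd x\le b^2K_n(\eta).
\]
\end{lemma}

This lemma and all later ones are proved in Section~\ref{sec:lemmas}.

\section{Proofs of Theorems~\ref{th:lower}, \ref{th:stab}, and~\ref{th:per}}

We use the notation of Section~\ref{sec:dual}. Call an index $i$ \emph{small} if $w_i\le1/6$, \emph{medium} if $1/6<w_i<2/3$, and \emph{large} if $w_i\ge2/3$. Let $u_L$ be the maximum of $u_i$ over the large indices, with $u_L=-\infty$ if there are none. Besides Lemma~\ref{lem:euler}, the proofs have two ingredients. The first controls the small indices.

\begin{lemma}[Volume added by a low paraboloid]\label{lem:small}
For every small index $k$,
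\[
\int_{\{u_L>0\}}(u_k-u_L)_+\le w_k^{12/5}.
\]
\end{lemma}

The second controls the other indices. Fix $\kappa=0.0048$. For $w>1/6$ and a convex $n$-gon $P$, define
\[
V(w,P)=\begin{cases}
\frac\pi2(w-\frac16)^2,& w<2/3,\\[2pt]
\int_{P\cap B_{\sqrt w}}(w-\frac16-|x|^2)\,\dd x,& w\ge2/3,
\end{cases}
\]
and
\[
\sigma(w,P)=\beta w^{12/5}+\kappa(n-6)-V(w,P).
\]

\begin{lemma}[Inequality for one cell]\label{lem:cell}
We have $\sigma=\sigma(w,P)\ge0$. Moreover, there are absolute constants $\sigma_0,C>0$ with the following property. If $\sigma<\sigma_0n$, then $n=6$, $|w-1|\le C\sqrt\sigma$, and the vertices of $P$ lie within $C\sqrt\sigma$ of those of a regular hexagon with centre $0$ and circumradius $1$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Form the power diagram of the medium and large indices only. Let $I$ be the set of those whose power cell $P_i$ has positive area. For $i\in I$, let $n_i$ be the number of sides of $P_i$, and put $V_i=V(w_i,P_i-z_i)$ and $\sigma_i=\sigma(w_i,P_i-z_i)$.

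The small indices satisfy $u_k\le1/6$. Therefore, on $P_i$,
\[
u-\tfrac16\le\begin{cases}
(u_i-\frac16)_+& \text{if $i$ is medium},\\
0&\text{if $i$ is large and }u_i\le0,\\
u_i-\frac16+\sum_{k\text{ small}}(u_k-u_L)_+&\text{if $i$ is large and }u_i>0.
\end{cases}
\]
In the last case $u_L=u_i>0$. Integrating and using Lemma~\ref{lem:small}, we get
\[
\int_\Omega\big(u-\tfrac16\big)\le\sum_{i\in I}V_i+\sum_{k\text{ small}}w_k^{12/5}.
\]
This also holds if all indices are small, since the left-hand side is then non-positive. We insert it into~\eqref{eq:dual} and use Lemma~\ref{lem:euler} to find
\begin{equation}\label{eq:master}
a^2D_*\ge\sum_i\delta_i+\sum_{i\in I}\sigma_i+(\beta-1)\sum_{i\notin I}w_i^{12/5}.
\end{equation}
By Lemma~\ref{lem:cell} every term on the right is non-negative. This proves~\eqref{eq:lower} for $\alpha=12/7$, and monotonicity in $\alpha$ gives the rest.
\end{proof}

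\begin{proof}[Proof of Theorem~\ref{th:stab}]
We have $0\le D_*\le D$. If $D=0$, then~\eqref{eq:master} shows that every index lies in $I$ and has $\sigma_i=0$. By Lemma~\ref{lem:cell}, $w_i=1$ and $P_i$ is a regular hexagon of circumradius one centred at $z_i$. As the $w_i$ are equal, the centres of adjacent hexagons are mirror images in their common side. This proves (a).

For (b), call $i\in I$ \emph{regular} if $\sigma_i<\sigma_0n_i$. After decreasing $\sigma_0$, every regular index satisfies $w_i\le2$ and $z_i+B_{1/2}\subset P_i$. Let $Z'$ consist of the regular indices whose power cells share sides only with regular power cells. By~\eqref{eq:master}, the sum of $n_i$ over the irregular $i\in I$ is at most $CD$. So is the number of medium and large indices outside $I$. Hence at most $CD$ medium and large indices lie outside $Z'$.

An index with $1/2\le v_i\le2$ is not small, so such indices contribute at most $CD$ to the mass outside $Z'$. For $v\notin[1/2,2]$ we have
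\[
f_\alpha(v)-f_{12/7}(v)=v\int_1^v(t^{-2/7}-t^{\alpha-2})\,\dd t\ge c(\alpha)\,v,\qquad c(\alpha)>0.
\]
The remaining indices therefore have total mass at most $C(D-D_*)$. This bounds the first sum in (b).

Now let $i\in Z'$. If $P_k$ shares a side with $P_i$, then $|z_i-z_k|\ge1$, so the affine function $u_k-u_i$ has slope at least $2$. Thus $\{x\in\Omega:u-u_i\le t\}$ lies in the hexagon obtained by moving each side of $P_i$ outwards by $t/2$. It follows that
\[
|A_i\setminus P_i|\le Ct+\delta_i/t\qquad(0<t\le1).
\]
Since also $|A_i|\le C$, we obtain $|A_i\setminus P_i|^2\le C\delta_i$. By Lemma~\ref{lem:cell}, there is a regular hexagon $X_i$ of area $a$ centred at $z_i$ with $|P_i\triangle X_i|\le C\sqrt{\sigma_i}$, and $\big||A_i|-|P_i|\big|\le C\sqrt{\sigma_i}$. Hence $|A_i\triangle X_i|^2\le C(\delta_i+\sigma_i)$. Sum this using~\eqref{eq:master} and undo the dilation.
\end{proof}

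\begin{proof}[Proof of Theorem~\ref{th:per}]
Identity~\eqref{eq:dual} holds on the torus. Lift the points periodically to the plane. Then $u$ lifts to the maximum of a periodic family of paraboloids, and the power cells are bounded convex polygons. Integrate the pointwise bound on $u-1/6$ over a fundamental domain. The terms belonging to the lifts of one index add up to a single integral in the plane. Only finitely many paraboloids are positive on a given disc, so Lemma~\ref{lem:small} applies. We obtain~\eqref{eq:master} again, and conclude as before.
\end{proof}

\section{Proof of Theorem~\ref{th:limit}}\label{sec:limit}

Take a periodic partition of the plane into bounded sets, finitely many per period, each containing a marked point. We \emph{crop} it to $R\Omega$ by intersecting each set with $R\Omega$, discarding null sets, and moving the marked point into the remaining piece if necessary. Since $|\partial\Omega|=0$, only $o(R^2)$ sets are cut. Each of them contributes a bounded amount to the energy, because $\alpha\ge0$.

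Cropping the honeycomb of unit-area hexagons gives $\limsup e_\alpha(R)\le c_6$. Now let $\alpha\le12/7$, and fix a square $Q'\supset\overline\Omega$. Extend a configuration $\mu$ on $R\Omega$ to $RQ'$ by cropping the honeycomb to $R(Q'\setminus\Omega)$. Theorem~\ref{th:lower} gives
\[
c_6|RQ'|\le E_\alpha(\mu)+c_6|R(Q'\setminus\Omega)|+o(R^2),
\]
uniformly in $\mu$. Hence $e_\alpha(R)\to c_6$.

Finally let $\alpha>12/7$. The honeycomb has two vertices per unit area, and the squared circumradius of its hexagons is $1/a=\frac{12}5c_6$. Remove a disc of area $\e/2$ around each vertex, and make it a new set marked at its centre. Per unit area, the transport cost of this partition and the sum of the $\alpha$th powers of its areas are
\begin{equation}\label{eq:dust}
c_6\big(1-\tfrac{12}5\e\big)+O(\e^{3/2})
\qquad\text{and}\qquad
(1-\e)^\alpha+2(\e/2)^\alpha=1-\alpha\e+O(\e^{3/2}).
\end{equation}
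Cropping gives
\[
\limsup_{R\to\infty}e_\alpha(R)\le c_6\Big[1+\Big(\frac\alpha{\alpha-1}-\frac{12}5\Big)\e\Big]+O(\e^{3/2}),
\]
which is less than $c_6$ for small $\e$. \qed

\medskip
\noindent\emph{Remark.} At $\alpha=12/7$ this construction has excess energy $O(\e^{3/2})$ per unit area, while the small particles carry mass $\e$ per unit area. So Theorem~\ref{th:stab}(b) fails at the endpoint.

\section{Proof of Theorem~\ref{th:p}}

The quantity $e^{pH_\alpha/2}W_p/|\Omega|^{1+p/2}$ is invariant under dilations. Cropping the honeycomb to large squares shows that $C_p(\alpha)\le\gamma_p$ in all cases. For real $p$, let
\[
M_p=\int_0^1\Big(\frac{3+x^2}4\Big)^{p/2}\dd x.
\]
This is the mean of $|x|^p$ over the boundary of the regular hexagon of circumradius one. The mean over the hexagon itself is $2M_p/(p+2)=a^{p/2}\gamma_p$.

\subsection*{Part (a)}
Dilate the square so that $|\Omega|=e^{H_\alpha(\mu)}$. Then $\sum_zf_\alpha(v_z)=0$. For $\alpha\le12/7$, Theorem~\ref{th:lower} gives $W_2\ge c_6|\Omega|=c_6|\Omega|^2e^{-H_\alpha}$, as required. For $\alpha>12/7$, equation~\eqref{eq:dust} gives
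\[
C_2(\alpha)\le c_6\big(1-\tfrac{12}5\e\big)(1-\alpha\e)^{1/(1-\alpha)}+O(\e^{3/2})<c_6
\]
for small $\e$.

\subsection*{Part (b)}
Since $H_\alpha$ is non-increasing in $\alpha$, it suffices to take $\alpha=1$. Put
\[
k(\varphi)=\frac{\pi}{3\sqrt3}\sin2\varphi-\varphi\qquad(0\le\varphi\le\pi/6).
\]
This function is concave and vanishes at both endpoints. Its maximum, at $\cos2\varphi=3\sqrt3/(2\pi)$, is $0.0413\ldots<1/24$.

\begin{lemma}[Area of a union of unequal discs]\label{lem:discs}
Let $\Omega$ be a convex polygon with at most six sides, and let $U$ be a finite union of discs with distinct centres and radii $r_i>0$. For all $r\geq0$ and $0\le\varphi<\pi/6$,
\[
|\Omega\cap U|\le\sqrt3\tan\varphi\,|\Omega|+\sum_i\big[(\pi-6\varphi)r_i^2+6k(\varphi)(r_i-r)^2\big].
\]
\end{lemma}

Set $t_0=(3/4)^{p/2}$, $\nu=1+2/p$ and $\tau=M_p/\nu$. For $t_0\le t\le1$ define $\varphi(t)\in[0,\pi/6]$ by $t=t_0\sec^p\varphi$, and let $\varphi(t)=0$ for $t<t_0$. Put $\Psi(t)=\pi-6\varphi(t)$ and
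\begin{align*}
\Lambda(s)&=\int_{-\infty}^1(t+s)_+^{2/p}\,\Psi(t)\,\dd t,\\
\EE(s)&=\int_{t_0}^1 6k(\varphi(t))\big((t+s)_+^{1/p}-t^{1/p}\big)^2\,1_{\{t+s>0\}}\,\dd t .
\end{align*}

\begin{lemma}[Exponential majorant]\label{lem:exp}
If $1\le p\le6$, then $\Lambda(s)+\EE(s)\le a\tau e^{s/\tau}$ for all $s\in\R$.
\end{lemma}

Take a configuration on a square $\Omega$, dilated so that $|\Omega|=ae^{H_1}$, with points $z_i$ and cells $A_i$. Set
\[
s_i=\tau\log(|A_i|/a),\qquad G(x)=\min_i\big(|x-z_i|^p-s_i\big).
\]
Then $\sum_i|A_i|s_i=0$, so $W_p\ge\int_\Omega G$. The set $\{G<t\}$ is the union of the discs with centres $z_i$ and radii $(t+s_i)^{1/p}$, taken over the indices with $t+s_i>0$. Apply Lemma~\ref{lem:discs} with $r=t_+^{1/p}$ and $\varphi=\varphi(t)$, and integrate over $t<1$. Integration by parts gives $\int_{t_0}^1\sqrt3\tan\varphi\,\dd t=1-M_p$. Hence
\[
\int_\Omega(1-G)\le\int_{-\infty}^1|\Omega\cap\{G<t\}|\,\dd t
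\le(1-M_p)|\Omega|+\sum_i\big(\Lambda(s_i)+\EE(s_i)\big).
\]
By Lemma~\ref{lem:exp} the last sum is at most $\tau|\Omega|$. Therefore
\[
W_p\ge(M_p-\tau)|\Omega|=a^{p/2}\gamma_p|\Omega|=\gamma_p|\Omega|^{1+p/2}e^{-pH_1/2},
\]
which proves (b).

\subsection*{Part (c)}
Colour the honeycomb of circumradius one with three colours, so that adjacent hexagons have different colours. Parametrize each side by $x\in[-\frac12,\frac12]$, and let $\rho(x)=(\frac34+x^2)^{1/2}$. Take a smooth even function $g\ge0$ with compact support in $(-\frac12,\frac12)$. Push every side of every hexagon of the first colour outwards by $\e g(x)$, and keep all centres fixed.

For each displaced side, the cost increases by
\[
\frac{\sqrt3}2\,p\,\e^2\int\rho^{p-2}g^2+O(\e^3).
\]
There are six such sides for every three hexagons, whose original cost is $6aM_p/(p+2)$. The three areas become $a(1+2\delta)$, $a(1-\delta)$ and $a(1-\delta)$, where $\delta=\frac2{\sqrt3}\e\int g$. In the limit of large squares, this changes $H_\alpha$ by $-\alpha\delta^2+O(\e^3)$. Cropping therefore gives
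\[
\log\frac{C_p(\alpha)}{\gamma_p}\le\frac{p\e^2}3\bigg[\frac{p+2}{M_p}\int\rho^{p-2}g^2-2\alpha\Big(\int g\Big)^2\bigg]+O(\e^3).
\]
Choosing $g$ close to $\rho^{2-p}$ in $L^2$, we find that $C_p(\alpha)<\gamma_p$ whenever
\begin{equation}\label{eq:unstable}
2\alpha M_pM_{2-p}>p+2 .
\end{equation}
For $m=p/2-1\ge25$ we have
\begin{align*}
M_p&\ge\int_0^1x\Big(\frac{3+x^2}4\Big)^{m+1}\dd x\ge\frac{1.99}{m+2},\\
M_{2-p}&\ge\Big(\frac43\Big)^m\int_0^1e^{-mx^2/3}\,\dd x\ge\frac{1.53}{\sqrt m}\Big(\frac43\Big)^m .
\end{align*}
So $\alpha>\alpha_p$ implies~\eqref{eq:unstable}. Finally, $\alpha_p$ decreases to zero on $[52,\infty)$, and $\alpha_{52}=0.914\ldots$ \qed

\section{Proofs of the Lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:poly}, the bound for polygons]
By scaling we may take $b=1$. If $0$ is not interior to $P$, then $P$ lies in a half-plane bounded by a line through $0$, and the integral is at most $\pi/4<K_n(\eta)$.

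Otherwise let $\rho(\vartheta)$ be the radial function of $P\cap B_r$. The integral equals $\frac14\int_0^{2\pi}[1-(\rho^2-1)^2]\,\dd\vartheta$. Let the $l$th side of $P$ have outer normal direction $\vartheta_l$, and let $y_l$ be the squared distance of its line from $0$. Define
\[
\omega_l(\vartheta)=\big(\eta^2-(y_l\sec^2(\vartheta-\vartheta_l)-1)^2\big)_+
\]
for $|\vartheta-\vartheta_l|<\pi/2$, and $\omega_l=0$ on the rest of the circle. Where $\rho=r$ we have $(\rho^2-1)^2\ge\eta^2$. Elsewhere $\rho^2=y_l\sec^2(\vartheta-\vartheta_l)$ for some $l$. Therefore
\begin{equation}\label{eq:omega}
\int_{P\cap B_r}(1-|x|^2)\,\dd x-\frac\pi2(1-\eta^2)\le\frac14\int\max_l\omega_l\le\frac14\sum_l\int\omega_l=\sum_lJ(y_l),
\end{equation}
where
\[
J(y)=\frac12\int_0^{\pi/2}\big(\eta^2-(y\sec^2\vartheta-1)^2\big)_+\,\dd\vartheta .
\]
For $y\ge1+\eta$ we have $J=0$. For $y\le1-\eta$, substitute $s=y\sec^2\vartheta$, so that $\dd\vartheta=\sqrt y\,\dd s/(2s\sqrt{s-y})$. This shows that $J$ is non-decreasing there. For $1-\eta<y<1+\eta$, define $T>0$ by $y(1+T^2)=1+\eta$. Then
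\begin{equation}\label{eq:J}
J'(y)=-\int_0^T\big(y(1+t^2)-1\big)\,\dd t=\tfrac23T\big(1-\tfrac\eta2-y\big).
\end{equation}
So $J$ is largest at $y=1-\eta/2$. There $T=\tan\theta(\eta)$ and $J=\frac12[yT-(1-\eta^2)\theta(\eta)]=j(\eta)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}, on low paraboloids]
We may assume that a large index exists and that $z_k=0$. Write $w=w_k\le1/6$. The function
\[
\phi(x)=u_k(x)-u_L(x)=\min_{i\text{ large}}\big(w-w_i+|z_i|^2-2x\cdot z_i\big)
\]
is concave and piecewise affine, and none of its pieces is constant. On $\{\phi=t\}$, the condition $u_L>0$ means $|x|^2<w-t$. With $\rho=\sqrt{w-t}$, the coarea formula gives
\begin{equation}\label{eq:coarea}
\int_{\{u_L>0\}}\phi_+=\int_0^wt\int_{\{\phi=t\}\cap B_\rho}\frac{\dd\mathcal H^1}{|\nabla\phi|}\,\dd t .
\end{equation}

For almost every $t$, the set $\{\phi=t\}\cap B_\rho$ is either empty or part of the boundary of the convex body $Y=\{\phi\ge t\}\cap\overline B_\rho$. On $\partial Y$ let $h=x\cdot\mathbf n$, where $\mathbf n$ is the outer unit normal, so that $|h|\le\rho$. On the side that belongs to the large index $i$, put $d=|z_i|$. There $\mathbf n=z_i/d$, $|\nabla\phi|=2d$ and $d^2-2dh=w_i-\rho^2$. Since $w_i\ge2/3$, it follows that $d\ge h+\sqrt{h^2+2/3-\rho^2}$, and so
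\[
\frac1d\le\frac{\sqrt{h^2+2/3-\rho^2}-h}{2/3-\rho^2}\le\frac{\sqrt{2/3}-h}{2/3-\rho^2}.
\]
The last expression is positive on all of $\partial Y$. Moreover $\int_{\partial Y}h=2|Y|\ge0$, and $\mathcal H^1(\partial Y)\le2\pi\rho$ by convexity. Hence the inner integral in~\eqref{eq:coarea} is at most
\[
\frac{\pi\rho\sqrt{2/3}}{2/3-\rho^2}\le\pi\sqrt{3/2}\;\rho\,(1+2\rho^2),
\]
where we used $\rho^2\le1/6$. Consequently
\[
\int_{\{u_L>0\}}\phi_+\le\pi\sqrt{\frac32}\Big(\frac4{15}w^{5/2}+\frac8{35}w^{7/2}\Big)\le\frac{32\pi}{105}\sqrt{\frac32}\,w^{5/2}<1.18\,w^{5/2}.
\]
Since $w^{-1/10}\ge6^{1/10}>1.19$, this is at most $w^{12/5}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cell}, the inequality for one cell]
Write $b=w-1/6$ and $\xi=w-1$, so that $b=5/6+\xi$.

First let $w<2/3$. The function $\beta w^{12/5}-\frac\pi2b^2$ is concave on $[1/6,2/3]$, because $\frac{84}{25}\beta(2/3)^{2/5}<3.1<\pi$. Its values at the endpoints are $0.01468\ldots$ and $0.01639\ldots$ Since $3\kappa=0.0144$, we get $\sigma\ge0.0002+\kappa(n-3)$.

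From now on let $w\ge2/3$. By Lemma~\ref{lem:poly},
\begin{equation}\label{eq:V}
V\le b^2K_n(\eta)\qquad\text{for }0\le\eta\le\min\{1/5,1/(6b)\}.
\end{equation}
Let $S(w)=\beta w^{12/5}-b^2K_6(1/5)=\beta(w^{12/5}-\frac{36}{25}b^2)$. Then $S(1)=S'(1)=0$ and $S''$ is increasing, so $S(w)/\xi^2$ is increasing. This ratio equals $0.174\ldots$ at $w=2/3$ and tends to $0.259\ldots$ at $w=1$. Hence
\begin{equation}\label{eq:S}
S\ge0.17\,\xi^2\quad(w\ge2/3),\qquad S\ge0.25\,\xi^2\quad(w\ge1).
\end{equation}
Minimizing over $\xi$ also gives, for $0<c<0.17$,
\begin{equation}\label{eq:quad}
0.17\,\xi^2-cb^2\ge-\frac{25}{36}\cdot\frac{0.17c}{0.17-c}.
\end{equation}

\emph{The case $n\ge8$.} Take $\eta=0$ in~\eqref{eq:V}. Since $\pi/2-K_6(1/5)<0.012$, inequalities~\eqref{eq:S} and~\eqref{eq:quad} give
\[
\sigma\ge\kappa(n-6)-0.009=0.0006+\kappa(n-8).
\]

\emph{The case $n=7$.} If $w\le4/3$, take $\eta=1/7$. We have $K_7(1/7)=1.5645\ldots$ and $K_6(1/5)=1.5588\ldots$ Using~\eqref{eq:quad} with $c=0.006$ gives $\sigma\ge\kappa-0.0044>0$. If $w>4/3$, take $\eta=0$. Then $\xi/b>2/7$, so $\sigma\ge\kappa+0.17\xi^2-0.012b^2\ge\kappa$.

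\emph{The case $n\le6$.} Take $\eta=\min\{1/5,1/(6b)\}$. We claim that
\begin{equation}\label{eq:claim}
\beta w^{12/5}-b^2K_6(\eta)\ge0.17\,\xi^2,\qquad b^2j(\eta)\ge j_0\big(1-\tfrac{12}5|\xi|\big),
\end{equation}
where $j_0=\frac{25}{36}j(1/5)=0.005889\ldots$ For $w\le1$ we have $\eta=1/5$, and the claim follows from~\eqref{eq:S} and $b^2j(\eta)=j_0(1+\frac65\xi)^2$.

Let $w>1$, so that $\eta=1/(6b)$. The function $\theta(\eta)$ is concave, because its inverse $2\sin^2\theta/(3-2\sin^2\theta)$ is increasing and convex on $[0,\pi/6]$. Thus $6\theta(x)\ge5\pi x$ on $[0,1/5]$, and
\[
b^2\big(K_6(\eta)-K_6(\tfrac15)\big)=b^2\int_\eta^{1/5}x\big(\pi-6\theta(x)\big)\,\dd x\le\frac\pi{50}b^2(1-5\eta)^2=\frac\pi{50}\xi^2 .
\]
Together with~\eqref{eq:S}, this gives the first inequality in~\eqref{eq:claim}. Concavity also shows that $j(\eta)/\eta^3=\int_0^1x\,\theta(\eta x)\eta^{-1}\,\dd x$ is non-increasing. Hence $b^2j(\eta)\ge b^2(5\eta)^3j(1/5)=j_0(1+\frac65\xi)^{-1}$, which gives the second.

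From~\eqref{eq:V} and~\eqref{eq:claim} we obtain
\[
\sigma\ge0.17\,\xi^2+(6-n)\big(0.00108-0.0142|\xi|\big).
\]
For $n=6$ this is non-negative. For $n=3,4,5$ it is at least
\[
(6-n)\Big(\frac{0.17}3\xi^2-0.0142|\xi|+0.00108\Big)\ge0.0001 .
\]

\emph{Near equality.} We have shown that $\sigma\ge0$. We have also shown that $\sigma/n$ is bounded below by a positive constant unless $n=6$ and $w\ge2/3$. Suppose that we are in this last case and that $\sigma$ is small. Then $\xi=O(\sqrt\sigma)$ and $\eta=1/5+O(\sqrt\sigma)$. The origin is interior to $P$, since otherwise $V\le\pi b^2/4$ and $\sigma$ would not be small. Apply~\eqref{eq:omega} to $b^{-1/2}P$. By~\eqref{eq:claim},
\[
\sum_{l=1}^6\big(j(\eta)-J(y_l)\big)+\frac14\int\Big(\sum_l\omega_l-\max_l\omega_l\Big)\le\frac\sigma{b^2}.
\]
The maximum of $J$ is unique, and by~\eqref{eq:J} it is non-degenerate. So $y_l=9/10+O(\sqrt\sigma)$, and the lines containing the sides of $P$ have distance $\sqrt{by_l}=\sqrt3/2+O(\sqrt\sigma)$ from the origin.

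It follows that each $\omega_l$ is supported on an arc of length $\pi/3+O(\sqrt\sigma)$ centred at $\vartheta_l$. On this arc it is at least a fixed multiple of the distance to the endpoints. By the last display, two of these arcs can only overlap in length $O(\sqrt\sigma)$. So the six gaps between consecutive $\vartheta_l$ are at least $\pi/3-O(\sqrt\sigma)$. They add up to $2\pi$, and hence each equals $\pi/3+O(\sqrt\sigma)$. The statement about the vertices follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:discs}, on unions of discs]
The case $\varphi=0$ is trivial. Otherwise let $\lambda=\sqrt3\tan\varphi\in(0,1)$ and $\psi(\vartheta)=\arctan(\lambda\tan\vartheta)$. We first show that every convex $n$-gon $P$ satisfies
\begin{equation}\label{eq:onedisc}
|P\cap B_1|-\lambda|P|\le\pi-n\psi(\pi/n)\le\pi-6\varphi+6k(\varphi)\Big(1-\frac6n\Big).
\end{equation}

Fejes T\'oth's moment lemma~\cite{FT} states that for non-increasing $g$, among convex $n$-gons of given area, $\int_Pg(|x|)\,\dd x$ is largest for the regular one centred at $0$. So we may assume that $P$ is regular and centred at $0$. The derivative of the left-hand side of~\eqref{eq:onedisc} with respect to the inradius is $\mathcal H^1(\partial P\cap B_1)-\lambda\mathcal H^1(\partial P)$. The fraction of $\partial P$ inside $B_1$ is non-increasing in the inradius, and it equals $\lambda$ when the inradius is $\cos\psi(\pi/n)$. Evaluating there gives the first inequality.

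For the second, note that
\[
\Big(\frac{\psi(\vartheta)}\vartheta\Big)'=\int_0^1x\,\psi''(x\vartheta)\,\dd x,\qquad
\psi''(\vartheta)=\frac{\lambda(1-\lambda^2)\sin2\vartheta}{(1-(1-\lambda^2)\sin^2\vartheta)^2}.
\]
We have $\psi''(\vartheta_1)\le\psi''(\vartheta_2)$ whenever $0\le\vartheta_1\le\vartheta_2$ and $\vartheta_1+\vartheta_2\le\pi/2$. Hence on $(0,\pi/3]$ the function $\psi(\vartheta)/\vartheta$ lies above its tangent at $\pi/6$. At $\pi/6$ its value is $6\varphi/\pi$ and its slope is $36k(\varphi)/\pi^2$. Taking $\vartheta=\pi/n$ proves~\eqref{eq:onedisc}.

Now form the power diagram of the functions $r_i^2-|x-z_i|^2$ in $\Omega$, where the $z_i$ are the centres of the discs. The set $P_i\cap U$ is contained in the $i$th disc. Write $k=k(\varphi)$. By~\eqref{eq:onedisc} and Lemma~\ref{lem:euler},
\[
|\Omega\cap U|-\lambda|\Omega|\le\sum_{|P_i|>0}\Big[(\pi-6\varphi)r_i^2+6kr_i^2\Big(1-\frac6{n_i}\Big)-kr^2(n_i-6)\Big].
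\]
The lemma follows from $36r_i^2/n_i+n_ir^2\ge12r_ir$, since the remaining discs contribute non-negative terms.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exp}, the exponential majorant]
Both $\Lambda$ and $\EE$ vanish for $s\le-1$, so let $s>-1$. Put $q=1/\tau$.

\emph{Bounds on $\tau$.} We have $M_1=\frac12+\frac38\log3>0.9119$. By Jensen's inequality,
\[
\tau\ge\tau_*(p):=\frac p{p+2}\,0.9119^p .
\]
Both $\tau_*$ and $(\nu+1)\tau_*=\frac{2p+2}{p+2}\,0.9119^p$ are log-concave in $p$. The latter exceeds $1$ at $p=1$ and at $p=6$. Since also $M_p\le1$, we get
\begin{equation}\label{eq:q}
0\le q-\nu\le1 .
\end{equation}
Moreover $\tau_*(1)>0.3$, $\tau_*(2)>0.4$ and $\tau_*(6)>0.4$. Log-concavity then gives
\begin{equation}\label{eq:tau}
\tau\ge0.3+0.08(p-1)\quad(1\le p\le2),\qquad\tau\ge0.4\quad(2\le p\le6).
\end{equation}

\emph{The main term.} Integration by parts gives
\[
\Lambda(s)=\frac6\nu\int_0^{\pi/6}(t_0\sec^p\varphi+s)_+^\nu\,\dd\varphi.
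\]
In particular $\Lambda(0)=a\tau$ and $\Lambda'(0)=a$. Writing $1+s=(t+s)+(1-t)$, we also find
\[
(1+s)\Lambda'(s)-q\Lambda(s)=\int_{-\infty}^1(t+s)_+^{2/p}N(t)\,\dd t,\qquad N=-(1-t)\Psi'-(q-\nu)\Psi .
\]
By~\eqref{eq:q}, $N\le0$ for $t<t_0$. On $(t_0,1)$ the function $\Psi$ is convex with $\Psi(1)=0$, so $\Psi\le-(1-t)\Psi'$, and $N\ge0$ there.

The integral vanishes at $s=0$. We may therefore replace its kernel by
\[
(t+s)_+^{2/p}-\Big(\frac{(t_0+s)_+}{t_0}\Big)^{2/p}t_+^{2/p},
\]
which is zero or has the sign of $s(t_0-t)$. Thus $(1+s)\Lambda'-q\Lambda$ is zero or has the sign of $-s$. So $\Lambda(s)/(1+s)^q$ is largest at $s=0$, that is, $\Lambda(s)\le a\tau(1+s)^q$. Since $q\ge1$ and $e^s-1-s\ge s^2/e$ for $s\ge-1$, it follows that
\[
a\tau e^{qs}-\Lambda(s)\ge a\tau e^{(q-1)s}(e^s-1-s)\ge\Theta(\tau)s^2,\qquad\Theta(\tau):=a\tau e^{-1/\tau}.
\]
The function $\Theta$ is increasing and convex, with $\Theta(0.3)>0.027$, $\Theta'(0.3)>0.4$ and $\Theta(0.4)>0.085$. By~\eqref{eq:tau}, it remains to prove that
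\[
\EE(s)\le0.026\,ps^2\quad(1\le p\le2),\qquad \EE(s)\le0.085\,s^2\quad(2\le p\le6).
\]

\emph{The error term for $p\le2$.} We use $|(t+s)^{1/p}-t^{1/p}|\le|s|\,t^{1/p-1}$, $\dd t=pt\tan\varphi\,\dd\varphi$ and $t^{2/p-1}\le1$. These give
\[
\frac{\EE(s)}{ps^2}\le6\int_0^{\pi/6}k(\varphi)\tan\varphi\,\dd\varphi
\le6\int_0^{\pi/6}\Big(\frac{2\pi}{3\sqrt3}\sin^2\varphi-\varphi^2-\frac{\varphi^4}3\Big)\dd\varphi<0.026 .
\]

\emph{The error term for $p\ge2$.} Let $t_1=\max\{t_0,-s\}$. For $t_1<t<1$,
\[
|(t+s)^{1/p}-t^{1/p}|\le\frac{|s|}{t_0}\big(t^{1/p}-(t-t_1)^{1/p}\big)\le\frac{|s|}{t_0}\big(1-(t-t_1)^{1/p}\big).
\]
The first inequality follows from concavity of the $p$th root if $s\ge-t_0$, and from $|s|\ge t_0$ otherwise. Since $6k\le1/4$,
\[
\EE(s)\le\frac{s^2}{4t_0^2}\int_0^1(1-x^{1/p})^2\,\dd x=\frac{(4/3)^p}{2(p+1)(p+2)}\,s^2 .
\]
The last coefficient is log-convex in $p$. It equals $2/27<0.075$ at $p=2$ and is less than $0.051$ at $p=6$. This completes the proof.
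\end{proof}

\end{document}
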